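\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=black]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\epsilon}
\numberwithin{equation}{section}
\title{Rigidity, instability and uniqueness\\ of toric Einstein four-manifolds}
\author{Claude}
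\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a torus-invariant Einstein metric on a closed simply connected four-manifold with $b_2\geqslant2$ has no invariant infinitesimal Einstein deformation, and has exactly $b_2-1$ invariant unstable directions. The same holds with arbitrary cone angles along the invariant spheres. This settles a conjecture of Ozuch on the instability of these metrics, and shows that each manifold carries only finitely many of them.

Granting the compactness and gluing results of Li and Sun in the form quoted below, the theorem turns their count modulo two into an exact count. In particular, $\#_k(\mathbb S^2\times\mathbb S^2)$ and $k\mathbb{CP}^2\#(2k+1)\overline{\mathbb{CP}}{}^2$ then carry exactly one toric Einstein metric.
\end{abstract}

\section{Introduction}

A metric on a closed simply connected four-manifold $M$ is \emph{toric} if it is invariant under an effective action of $\mathbb T^2$. If it is also Einstein, Bochner's formula makes its Einstein constant positive, and we normalize it by
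\begin{equation}\label{eq:einstein}
\Ric(g)=3g.
\end{equation}
The solutions of \eqref{eq:einstein} are the critical points of $\mathcal S(g):=\int(S_g-6)\,dV_g$. On transverse-traceless (TT) tensors, the Hessian of $\mathcal S$ is $-\frac12L$, where $L:=\nabla^*\nabla-2\mathring R$ \cite{Bes87}. We call a toric Einstein metric \emph{nondegenerate} if $L$ has no kernel on invariant TT tensors. Its \emph{index} is the number of negative eigenvalues of $L$ on these tensors.

Toric Einstein metrics have recently turned out to be abundant. This raises a new question: \emph{how many Einstein metrics does a given torus action preserve, and what kind of critical points are they?}

\subsection{Known results and main theorems}

Put $M_k:=\#_k(\mathbb S^2\times\mathbb S^2)$ and $N_k:=k\mathbb{CP}^2\#(2k+1)\overline{\mathbb{CP}}{}^2$. A torus action is described by a cyclic list of \emph{rod vectors}, which generate its circle stabilizers \cite{OR70}. Put $A:=(1,0)$, $B:=(0,1)$ and $C:=(1,1)$. Earlier work falls into three groups.
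\begin{itemize}
\item \emph{Existence.} Ozuch \cite{Ozu26} constructed toric Einstein metrics on $M_k$ and $N_k$. Other constructions on $M_k$ are due to Li-Sun \cite{LS26}, Broder-Lafuente \cite{BL26} and Chu-Stern \cite{CS26}. Li and Sun prove more: every action with rod vectors in $\{\pm A,\pm B,\pm C\}$ preserves an Einstein metric, because a virtual count modulo two equals one. These actions realize all the diffeomorphism types that can occur.
\item \emph{Uniqueness and nondegeneracy.} Both are known for the six classical metrics, on $\mathbb S^4$, $\mathbb S^2\times\mathbb S^2$ and $\mathbb{CP}^2\#r\overline{\mathbb{CP}}{}^2$ with $r\leqslant3$ \cite[Theorems~1.4 and~7.4]{LS26}, see also \cite{BL26,CD26,Liu25}. These are the cases with $\min(b_2^+,b_2^-)\leqslant1$, where the metric is conformally K\"ahler or half conformally flat. For the new metrics, Ozuch shows that the kernel vanishes among deformations with dihedral symmetry \cite[Proposition~4.3]{Ozu26}.
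\item \emph{Instability.} Conformally K\"ahler examples are treated by Biquard-Ozuch \cite{BO23}. Ozuch proves that his metrics on $M_k$ are unstable, and conjectures the same for those on $N_k$ and for further families \cite[Proposition~6.3 and Section~8]{Ozu26}.
\end{itemize}

Our main result needs no special curvature, no discrete symmetry and no condition on the rod vectors.

\begin{theorem}\label{thm:main}
Every toric Einstein metric on a closed simply connected four-manifold $M$ with $b_2(M)\geqslant2$ is nondegenerate and has index exactly $b_2(M)-1$. The same holds for toric Einstein metrics with arbitrary cone angles along the invariant spheres, in the sense of Section~\ref{subsec:models}.
\end{theorem}

Thus the metrics on $M_k$ and $N_k$ have indices $2k-1$ and $3k$.

\begin{corollary}\label{cor:finite}
The round and Fubini-Study metrics are the only linearly stable toric Einstein metrics on closed simply connected four-manifolds. Each such manifold carries only finitely many toric Einstein metrics, up to scaling and isometry.
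\end{corollary}

The conical case of Theorem~\ref{thm:main} shows that the one-dimensional moduli spaces of Li and Sun cannot fold. This gives uniqueness.

\begin{theorem}\label{thm:unique}
Grant the results of \cite{LS26} quoted in Proposition~\ref{prop:LS}. Then every torus action with rod vectors in $\{\pm A,\pm B,\pm C\}$ preserves exactly one solution of \eqref{eq:einstein}, up to equivariant diffeomorphism. Moreover, for every $k\geqslant1$, each of $M_k$ and $N_k$ carries exactly one toric Einstein metric, up to scaling and isometry.
\end{theorem}

In particular, the four constructions on $M_k$ then produce the same metric. Proposition~\ref{prop:LS} collects several results of \cite{LS26} in the form in which the introduction of that paper summarizes them. We do not reprove them, and Theorem~\ref{thm:unique} should be read as conditional on that formulation. Theorem~\ref{thm:main} and Corollary~\ref{cor:finite} do not depend on it.

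\subsection{Strategy and analytic ingredients}

The orbit space is a polygon with $n=b_2+2$ corners, so its conformal class has $n-3$ moduli. We show that each of them contributes exactly one unstable direction. Let $\cQ$ be minus the Hessian of $\mathcal S$, let $\rho$ be the area of the orbits, and let $\Phi$ be their shape.
\medskip

\noindent\emph{The positive directions.} If $\rho$ and the conformal class of the polygon are fixed, then $\cQ\geqslant0$. This convexity underlies \cite[Section~4]{Ozu26} and \cite{CS26}. Together with the Lichnerowicz inequality, it bounds the index above by $n-3$.
\medskip

\noindent\emph{The negative directions.} The new step is to vary $\rho$ and the conformal class while freezing $\Phi$ and the function $w:=|d\sqrt\rho|^2+\rho$. On these variations, $\cQ$ equals one square $\|\cE\|^2$ minus nonnegative terms (Proposition~\ref{prop:identity}). The sign comes from an estimate on the Weyl curvature proved in \cite{BL26,LS26}. The identity is in the spirit of those used for black hole uniqueness \cite{Rob75}. For Ricci-flat metrics with four fixed points, a convexity property has been obtained from explicit formulas \cite{ADN26}.
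\medskip

\noindent\emph{The gauge.} The quantity $\cE$ is not invariant under diffeomorphisms. A vanishing theorem for the adjoint operator shows that a change of gauge makes it arbitrarily small (Proposition~\ref{prop:density}). Compactly supported vector fields suffice, so no degenerate boundary problem has to be solved.

\section{Geometric setup}

\subsection{The metrics and their local models}\label{subsec:models}

Let $\overline\Omega$ be a closed disk with $n$ corners and interior $\Omega$. Its sides are the \emph{rods}. Attach to them vectors $v_1,\dots,v_n\in\mathbb R^2$, consecutive ones being independent. On $\Omega\times\mathbb R^2$, consider
\[
g=h+G_{ij}\,d\phi_i\,d\phi_j,\qquad \rho:=\sqrt{\det G},\qquad \ell:=\log\rho,\qquad \Phi:=\rho^{-1}G:\Omega\to\mathbb H^2,
\]
where $\mathbb H^2$ has curvature $-1$. Near the rods $i$ and $i+1$ and their common corner, take $\phi$ modulo $2\pi(\mathbb Zv_i+\mathbb Zv_{i+1})$, and collapse the circles generated by $v_i$ and $v_{i+1}$ over these rods. We require $g$ to extend smoothly to each of these \emph{local models}.

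Every smooth toric Einstein metric has this form, with $n=b_2+2$ \cite{OR70,Liu25}. Replacing $v_i$ by $v_i/\beta_i$ describes a cone angle $2\pi\beta_i$ along the $i$-th invariant sphere.

All tensors below are invariant under translations in $\phi$. They are \emph{smooth} if they are smooth in the local models, and we integrate against $dV:=\rho\,dA_h$. Elliptic estimates, Rellich's lemma and integration by parts are local, so they hold as on a closed manifold. Hence so do the spectral theorem for $L$ and the decomposition of a symmetric tensor into a TT tensor, a Lie derivative $\cL_Vg$ and a multiple of $g$. The isometry $\phi\mapsto-\phi$ splits symmetric tensors into \emph{even} ones, which have no mixed horizontal-vertical components, and \emph{odd} ones, which have only those.

From now on $n\geqslant4$ and $g$ solves \eqref{eq:einstein}. Let $K$ be the curvature of $h$. For any metric of the above form,
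\begin{equation}\label{eq:scalar}
S_g=2K-2\rho^{-1}\Delta_h\rho+\tfrac12\bigl(|d\ell|^2-|d\Phi|^2\bigr),
\end{equation}
and the Einstein equation gives \cite[Proposition~2.1 and Section~5.1]{Ozu26}
\begin{equation}\label{eq:reduced}
\begin{gathered}
\Delta_h\rho=-6\rho,\qquad \diver_h(\rho\,d\Phi)=0,\qquad 4K=|d\Phi|^2-|d\ell|^2,\\
\Hess_h\ell=(K-3)h-\tfrac12d\ell^2-\tfrac12\Phi^*g_{\mathbb H^2}.
\end{gathered}
\end{equation}

\subsection{The Weyl curvature}

The two-forms $dA_h\pm*_g\,dA_h$ are eigenforms of $W^\pm$, with eigenvalues $\mu_\pm=K\pm\frac12\operatorname{Jac}\Phi-1$ \cite[Section~2]{BL26}.

\begin{lemma}\label{lem:weyl}
\begin{enumerate}
\item[(a)] On $\overline\Omega$, we have $\mu_\pm\leqslant0$ and $K<1$.
\item[(b)] The function $\rho$ has a single critical point $o\in\Omega$, which is a nondegenerate maximum.
\item[(c)] The Gauss curvature $K_t$ and the normal curvature $K_n$ of the surface over a rod satisfy $K_t-|K_n|\geqslant1$.
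\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \cite[Section~2]{BL26}, $\mu_\pm$ is smooth in the local models and solves
\[
\Delta_h\mu_\pm+3\langle d\ell,d\mu_\pm\rangle=12\mu_\pm+2|W^\pm|^2,
\]
and either $\mu_\pm<0$ on $\overline\Omega$ or $W^\pm\equiv0$. The proof there applies the maximum principle to $\rho^{3/2}\mu_\pm$, which vanishes on $\partial\Omega$, and then the strong maximum principle near each boundary point. It uses only the local models, so it covers cone angles. If both $W^\pm$ vanished, then $K\equiv1$, whereas Gauss-Bonnet gives $\int K\,dA_h=2\pi-\frac{n\pi}2\leqslant0$. Hence $2(K-1)=\mu_++\mu_-<0$.

(b) We follow \cite[Corollary~5.2]{Ozu26}. By \eqref{eq:reduced},
\begin{equation}\label{eq:concave}
\Hess_h\sqrt\rho=\sqrt\rho\,\bigl(\tfrac12(K-3)h-\tfrac14\Phi^*g_{\mathbb H^2}\bigr)<0.
\end{equation}
So every critical point is a nondegenerate maximum. Since $\rho$ vanishes on $\partial\Omega$ and $\Omega$ is connected, there is only one.

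(c) Over a rod, the stabilizer rotates $\Lambda^\pm$ about the $\pm$ part of the area form of this totally geodesic surface. So $W^\pm$ has eigenvalue $-2\mu_\pm$ on that axis, and $K_t\pm K_n=1-2\mu_\pm\geqslant1$.
\end{proof}

\subsection{The structure equations}

On $\Omega^*:=\Omega\setminus\{o\}$, let $(e_1,e_2)$ be the frame dual to $(d\ell,*d\ell)$. Put $\sigma:=d\ell+i{*d\ell}$ and $D:=e_1-ie_2$, so that $D\ell=1$ and $dF=\frac12(DF\,\sigma+\bar DF\,\bar\sigma)$ for every function $F$. With $\Phi_j:=d\Phi(e_j)$, define
\begin{equation}\label{eq:defs}
\begin{gathered}
\eps:=\frac4{|d\ell|^2},\qquad a:=1+\eps,\qquad w:=|d\sqrt\rho|^2+\rho=\frac{a\rho}\eps,\qquad dm:=d\ell\wedge*d\rho=\frac4\eps\,dV,\\
P:=\frac{|\Phi_1|^2-|\Phi_2|^2-2i\langle\Phi_1,\Phi_2\rangle}a,\qquad \Pi:=\frac{\eps^2}{a^2}\,\mu_+\mu_-.
\end{gathered}
\end{equation}
Since $\Delta_h\ell=-6-|d\ell|^2$, we have $d\sigma=-i(1+\frac32\eps)\,d\ell\wedge*d\ell$. Consequently, for every complex function $F$,
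\begin{equation}\label{eq:div}
d\bigl(\rho\IM(F\sigma)\bigr)=\RE\bigl(\bar DF-\tfrac32\eps F\bigr)\,dm.
\end{equation}

\begin{lemma}\label{lem:structure}
On $\Omega^*$, we have
\begin{gather}
0\leqslant\Pi\leqslant(1-|P|)^2,\qquad 1-|P|\geqslant\frac\eps a(1-K)>0,\qquad 4|\Phi_2|^2=a\bigl(|1-P|^2-\Pi\bigr),\label{eq:alg}\\
D\log w=-\tfrac12(1+P),\qquad D\eps=\tfrac12\eps a(3+P),\label{eq:Dw}\\
2\bar DP=2P-1-|P|^2+\Pi+\eps\bigl(3P-|P|^2\bigr).\label{eq:DP}
\end{gather}
\end{lemma}

\begin{proof}
Put $\Sigma:=|\Phi_1|^2+|\Phi_2|^2=a-\eps(1-K)$. The two nonnegative numbers $a^{-1}(\Sigma\pm2\Phi_1\wedge\Phi_2)=1+\frac\eps a\mu_\pm$ are at most $1$, and their product is $|P|^2$. Hence
\[
\Pi=1+|P|^2-2\Sigma/a\geqslant0\qquad\text{and}\qquad |P|\leqslant\Sigma/a,
\]
which gives \eqref{eq:alg}.

By \eqref{eq:concave}, $dw=\frac\rho2\bigl((K-1)\,d\ell-\frac12\Phi^*g_{\mathbb H^2}(\nabla\ell,\cdot)\bigr)$. This is the first identity of \eqref{eq:Dw}. The second follows from $\eps/a=\rho/w$.

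In a conformal coordinate $z$, we have $D=\ell_z^{-1}\partial_z$ and $\langle\Phi_z,\Phi_z\rangle=aP\ell_z^2$. The equations for $\Phi$ and $\rho$ read
\[
\nabla_{\bar z}\Phi_z=-\tfrac12(\ell_{\bar z}\Phi_z+\ell_z\Phi_{\bar z})\qquad\text{and}\qquad \ell_{z\bar z}=-(1+\tfrac32\eps)|\ell_z|^2.
\]
They give $\bar D(aP)=(1+3\eps)aP-\Sigma$. Substituting $\bar Da=\frac12\eps a(3+\bar P)$ yields \eqref{eq:DP}.
\end{proof}

Put $\Gamma:=|d\log(\rho w)|$. By \eqref{eq:Dw}, $|1-P|=\sqrt\eps\,\Gamma$. Fix a collar $\Omega_0:=\{\ell\leqslant\ell_0\}$ with $\ell_0<\min\{-1,\ell(o)\}$. The function $\eps$ is bounded on $\Omega_0$.

\begin{lemma}\label{lem:hardy}
Every tensor $\kappa\in H^1$ satisfies
\[
\int_{\Omega_0}\Bigl(\Gamma^2+\Gamma^{-2}+\frac{|d\ell|^2}{\ell^2}\Bigr)|\kappa|^2\,dV\leqslant C\|\kappa\|_{H^1}^2.
\]
\end{lemma}

\begin{proof}
The function $F:=4\rho w=|d\rho|^2+4\rho^2$ is smooth in the local models. It has a nondegenerate zero at each corner, so $\Gamma$ is comparable there to the inverse of the distance to the corner. Elsewhere $\Gamma$ is bounded.

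On an open rod, $\sqrt F$ is a constant multiple of the length of the rotation field of the surface over the rod. So $(\sqrt F)''=-K_t\sqrt F<0$ by Lemma~\ref{lem:weyl}(c), and $F$ has a single critical point along the rod, which is nondegenerate. In the normal direction, \eqref{eq:alg} gives $\Gamma\geqslant c\sqrt\eps$, and $\sqrt\eps$ is comparable to the distance to the rod. Thus $\Gamma$ is bounded below by a multiple of the distance to $n$ circles. The first two estimates are therefore Hardy's inequalities in codimensions four and three.

For the third, we may assume that $\kappa$ is compactly supported in the interior of the collar, since the set over $\partial\Omega$ has codimension two and hence zero capacity. Integrating \eqref{eq:div} for the function $|\kappa|^2/\ell$ gives
\[
\int\frac{|\kappa|^2}{\ell^2}\,dm=\int\frac{e_1|\kappa|^2-\frac32\eps|\kappa|^2}{\ell}\,dm,
\]
and the Cauchy-Schwarz inequality concludes.
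\end{proof}

\section{The second variation}

Let $\cQ$ be minus the Hessian of $\mathcal S$ at $g$. It is a bounded form on $H^1$, and it satisfies the standard identities
\begin{equation}\label{eq:Q}
\begin{gathered}
\cQ(\cL_Vg,\cdot)=0,\qquad \cQ(\kappa,\kappa')=\tfrac12\int\langle L\kappa,\kappa'\rangle\,dV\quad\text{if $\kappa$ is TT},\\
\cQ(g,\kappa)=3\int\tr\kappa\,dV,\qquad \cQ(fg)=\int\bigl(12f^2-3|df|^2\bigr)\,dV.
\end{gathered}
\end{equation}

Let $\kappa$ be even. Write its vertical part as $fG+\rho\xi$, where $f$ is the variation of $\ell$ and $\xi$ that of $\Phi$. Let $\kappa_{jl}$ be its components in the unit frame $\hat e_j:=|d\ell|e_j$, and put
\begin{equation}\label{eq:split}
\begin{gathered}
4\nu:=\kappa_{11}-\kappa_{22}-2i\kappa_{12},\qquad 2b:=\kappa_{11}-af-2e_1f,\\
\kappa^+:=2b\,h+\rho\xi,\qquad \kappa^-:=\kappa-\kappa^+.
\end{gathered}
\end{equation}
The variation of $w$ in the direction $\kappa$ is $\dot w=-2b(w-\rho)$. So $\kappa^+$ fixes $\rho$ and the conformal class of $h$, while $\kappa^-$ fixes $w$ and $\Phi$.

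\subsection{The positive directions}

\begin{lemma}\label{lem:positive}
For every tensor $2bh+\rho\xi\in H^1$ and every $c\in\mathbb R$,
\[
\cQ(2bh+\rho\xi-cg)\geqslant\int\bigl(|\nabla\xi|^2+12b^2+12(b-c)^2\bigr)\,dV.
\]
\end{lemma}

\begin{proof}
For compact support in $\Omega$, use the path $(e^{2tb}h,\rho,\exp_\Phi t\xi)$ in \eqref{eq:scalar}. The curvature term is affine in $t$, the volume contributes $24\int b^2\,dV$, and the energy of $\Phi$ contributes at least $\int|\nabla\xi|^2dV$, as $\mathbb H^2$ is negatively curved. Cutting off near $\partial\Omega$ extends this inequality to $H^1$. By \eqref{eq:Q}, subtracting $cg$ adds $\int(12c^2-24bc)\,dV$.
\end{proof}

\subsection{The negative directions}

Define
\begin{equation}\label{eq:E}
\cE(\kappa):=Df-\frac{\eps P}{1-P}\,f-(1-\bar P)\nu\qquad\text{and}\qquad u:=\frac{1-|P|^2}{|1-P|^2}>0.
\end{equation}

\begin{proposition}\label{prop:identity}
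If $\kappa$ is even, smooth and compactly supported in $\Omega^*$, then
\[
\cQ(\kappa^-)=\int\bigl(a|\cE(\kappa)|^2-a\Pi|\nu|^2-Uf^2\bigr)\,dm,
\]
where
\begin{equation}\label{eq:U}
U:=\frac{\eps a}4\Bigl[(1-|P|^2)u(1+u)+\Pi\Bigl(u^2-\frac{2|P|^2}{|1-P|^2}\Bigr)+\eps(3-|P|^2)u^2\Bigr]>0.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a first-order Lagrangian.} On any surface, where $d\rho\neq0$,
\[
K=\Delta\log|d\rho|-\diver\bigl(|d\rho|^{-2}\,\Delta\rho\,\nabla\rho\bigr).
\]
So $\rho K$ equals $-\langle d\rho,d\log|d\rho|\rangle$ up to a divergence. Insert this in \eqref{eq:scalar}, and use $|d\rho|^2=4\rho(w-\rho)$ and $6=\frac32\eps|d\ell|^2$. Up to a divergence, we obtain
\[
\rho(S_g-6)=-\tfrac12\tr_h\cT,\qquad \cT:=\frac w{\rho(w-\rho)}\,d\rho^2+\frac2{w-\rho}\,d\rho\,dw+\rho\,\Phi^*g_{\mathbb H^2}.
\]
The form $\tr_h\cT\,dA_h$ depends on $h$ only through its conformal class.

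\emph{Step 2: differentiation.} Let $N$ be the trace-free horizontal part of $\kappa$; its eigenvalues are $\pm2|\nu|$. Keep $w$ and $\Phi$ fixed, and put $\rho_t:=\rho(1+tf)$. Let $h_t$ be the metric conformal to $h\exp(tN)$ for which $|d\sqrt{\rho_t}|^2=w-\rho_t$. This path is tangent to $\kappa^-$, and it computes $\cQ(\kappa^-)$ because $g$ is critical.

For a symmetric tensor $T$ on $\Omega^*$, put $\tr T:=T(e_1,e_1)+T(e_2,e_2)$ and $T^{2,0}:=T(D,D)$. Then
\begin{equation}\label{eq:second}
\cQ(\kappa^-)=\int\Bigl(\tfrac12\tr\ddot\cT-2\RE\bigl(\bar\nu\,\dot\cT^{2,0}\bigr)+2|\nu|^2\tr\cT\Bigr)\frac{dm}\rho.
\end{equation}
With $\theta:=df+f\,d\ell$, we compute
\begin{align*}
\dot\cT/\rho&=2a\,\theta\,d\ell+(\eps^2-1)f\,d\ell^2+2a(\theta+\eps f\,d\ell)\,d\log w+f\,\Phi^*g_{\mathbb H^2},\\
\ddot\cT/2\rho&=a\,\theta^2+2(\eps^2-1)f\,\theta\,d\ell+(1+\eps^3)f^2d\ell^2+2\eps af(\theta+\eps f\,d\ell)\,d\log w.
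\end{align*}
By Lemma~\ref{lem:structure}, the three terms of \eqref{eq:second} are given by
\begin{align*}
\tfrac12\tr\ddot\cT&=\rho a\bigl[|Df|^2+\eps f\RE\bigl((1-\bar P)Df\bigr)-\eps af^2\RE P\bigr],\\
\dot\cT^{2,0}&=\rho a\bigl[(1-P)Df-\eps Pf\bigr],\\
2\tr\cT&=4\rho|\Phi_2|^2=\rho a\bigl[|1-P|^2-\Pi\bigr].
\end{align*}

\emph{Step 3: completing the square.} Put $\gamma(P):=\frac2{1-P}-1-P$. The integrand of \eqref{eq:second}, against $dm$, equals
\[
a|\cE|^2-a\Pi|\nu|^2+\eps af\RE(\gamma\bar Df)-\eps a\Bigl(a\RE P+\frac{\eps|P|^2}{|1-P|^2}\Bigr)f^2.
\]
Integrate the third term by parts, using \eqref{eq:div} for $F=\frac12\eps a\gamma f^2$ and then \eqref{eq:Dw}. This gives the proposition with
\[
\frac{4U}{\eps a}=4a\RE P+\frac{4\eps|P|^2}{|1-P|^2}+\RE\Bigl(\gamma\bigl(3+\bar P+\eps(3+2\bar P)\bigr)+2\gamma'\,\bar DP\Bigr).
\]
Substitute \eqref{eq:DP} and the elementary identities
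\begin{align*}
\RE\gamma&=u-\RE P,&\RE(\bar P\gamma)&=\RE P+|P|^2u,\\
\RE\gamma'&=u^2-\frac{2|P|^2}{|1-P|^2},&\RE(P\gamma')&=u^2-\frac{1+|P|^2}{|1-P|^2}-\RE P.
\end{align*}
The terms in $\RE P$ cancel, and \eqref{eq:U} remains. Finally, by \eqref{eq:alg},
\[
\frac{2|P|^2\,\Pi}{|1-P|^2}\leqslant\frac{2|P|^2(1-|P|)^2}{|1-P|^2}\leqslant\tfrac12(1-|P|^2)u,
\]
so $U>0$.
\end{proof}

\subsection{The choice of gauge}

\begin{proposition}\label{prop:density}
As $V$ ranges over the smooth vector fields compactly supported in $\Omega^*$, the functions $\cE(\cL_Vg)$ are dense in the real Hilbert space $L^2(a\,dm;\mathbb C)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the operator.} Put $v:=\sigma(V)$. By Cartan's formula, the coefficient of $\bar\sigma$ in $\cL_V\sigma$ is $\frac12\bigl(\bar Dv+(1+\frac32\eps)v\bigr)$. As $h=\sigma\bar\sigma/|d\ell|^2$, the tensor $\cL_Vg$ has $f=\RE v$ and $2\nu=D\bar v+(1+\frac32\eps)\bar v$. Therefore
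\[
2\cE(\cL_Vg)=Dv+\bar PD\bar v-(1-\bar P)\bigl(1+\tfrac32\eps\bigr)\bar v-\frac{2\eps P}{1-P}\RE v.
\]
This operator is elliptic, since $|P|<1$.

\emph{Step 2: the adjoint.} Suppose that $Y\in L^2(a\,dm)$ satisfies $\int a\RE\bigl(Y\cE(\cL_Vg)\bigr)\,dm=0$ for all $V$. Then $y:=aY$ is smooth on $\Omega^*$. Integrating by parts with \eqref{eq:div}, and using \eqref{eq:DP}, gives
\[
Dy+P\,\overline{Dy}=\tfrac32\eps y-\tfrac12\bigl(1-|P|^2+\Pi+\eps(3-3P-|P|^2)\bigr)\bar y-2\eps\RE\frac{Py}{1-P}.
\]
This determines $Dy$. With $\lambda:=1+\Pi/(1-|P|^2)\geqslant1$, substitution shows that the solution is
\[
2Dy=\bigl(\lambda P+\eps(3+P)\bigr)y-\Bigl(\lambda+\eps+\frac{2\eps}{1-\bar P}\Bigr)\bar y.
\]
Since $2D\log a=\eps(3+P)$, it follows that
\[
D(Y^2)=\lambda PY^2-\Bigl(\lambda+\eps+\frac{2\eps}{1-\bar P}\Bigr)|Y|^2.
\]
As $\RE\frac2{1-\bar P}=1+u$, we obtain the pointwise inequality
\begin{equation}\label{eq:sign}
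\RE\bigl(D(Y^2)-\tfrac32\eps Y^2\bigr)\leqslant-\bigl(\lambda(1-|P|)+\eps(\tfrac12+u)\bigr)|Y|^2.
\end{equation}

\emph{Step 3: the boundary terms.} Put $I(t):=\int_{\{\ell=t\}}|Y|^2\,{*d\rho}\geqslant0$. By \eqref{eq:div} for $F=\bar Y^2$, the integral of the left-hand side of \eqref{eq:sign} over $\{s\leqslant\ell\leqslant t\}$ is at least $-I(s)-I(t)$.

We have $\int a|Y|^2\,d\ell\wedge*d\rho<\infty$. Since $a\geqslant1$, $I(s)$ tends to zero along a sequence $s\to-\infty$. Near $o$ we have $a\geqslant c/(\ell(o)-\ell)$, so $I(t)$ tends to zero along a sequence $t\to\ell(o)$. Hence \eqref{eq:sign} forces $Y=0$.
\end{proof}

\section{The kernel and the index}

\subsection{Extension to the rods and to the center}

Let $r$ be the distance to $o$. We call an even tensor $\kappa\in H^1$ \emph{admissible} if it is smooth over $\Omega$, if $\sqrt\eps\,\nabla^2\kappa\in L^2(\Omega_0)$, and if $f=O(r^2)$ and $\dot w=O(r^3)$ at $o$.

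\begin{lemma}\label{lem:extension}
If $\kappa$ is admissible, then $\kappa^\pm\in H^1$, $\cE(\kappa)\in L^2(a\,dm)$, and
\[
\cQ(\kappa^-)\leqslant\int\bigl(a|\cE(\kappa)|^2-Uf^2\bigr)\,dm.
\]
\end{lemma}

\begin{proof}
\emph{Near $o$.} Here $w-\rho$ and $\eps^{-1}$ are comparable to $r^2$, the measure $a\,dm$ is comparable to $dA_h$, and $1-|P|\geqslant c$ by \eqref{eq:alg}. So $2b=-\dot w/(w-\rho)$ is Lipschitz and $\cE$ is bounded.

\emph{On the collar.} Since $|1-P|=\sqrt\eps\,\Gamma$, we have
\[
a|\cE|^2\,dm\leqslant C\bigl(|df|^2+\Gamma^{-2}f^2+\Gamma^2|\nu|^2\bigr)\,dV,
\]
which is integrable by Lemma~\ref{lem:hardy}.

Let $S_j:=\frac12G^{-1}dG(\hat e_j)$ be the shape operators of the orbits. By \eqref{eq:reduced} and Lemma~\ref{lem:structure},
\[
|S_1|\leqslant C|d\ell|,\qquad |S_2|+|\nabla^h\hat e_1|\leqslant C(1+\Gamma),\qquad |d\sqrt\eps|+\sqrt\eps\,\Gamma\leqslant C.
\]
Horizontal covariant derivatives preserve the horizontal and vertical blocks. So, by \eqref{eq:split}, those of $\kappa^+$ are bounded by
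\begin{equation}\label{eq:bound}
C\bigl(|\nabla\kappa|+\sqrt\eps\,|\nabla^2\kappa|+(1+\Gamma)|\kappa|\bigr).
\end{equation}
By parity, the only other components of the derivative of an even tensor are
\[
(\nabla_Z\kappa)(\hat e_j,Z')=-\kappa(S_jZ,Z')+\sum_l\kappa_{jl}\langle S_lZ,Z'\rangle,\qquad Z,Z'\text{ vertical}.
\]
For $\kappa^+$ and $j=2$, this is $O(|S_2||\kappa^+|)$. For $j=1$,
\[
(\nabla_Z\kappa^+)(\hat e_1,Z')=(\nabla_Z\kappa)(\hat e_1,Z')-\kappa_{12}\langle S_2Z,Z'\rangle-(\eps f+2e_1f)\langle S_1Z,Z'\rangle.
\]
Both are bounded by \eqref{eq:bound}, which lies in $L^2$ by Lemma~\ref{lem:hardy}. Thus $\kappa^\pm\in H^1$.

\emph{Cutoffs.} Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\chi_j:=\chi(-\ell/j)\,\chi\bigl(-\log(\ell(o)-\ell)/j\bigr)$. Then
\[
(\chi_j\kappa)^-=\chi_j\kappa^-+2f(e_1\chi_j)h\qquad\text{and}\qquad \cE(\chi_j\kappa)=\chi_j\cE(\kappa)+fD\chi_j.
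\]
On the collar, the first two $e_1$-derivatives of $\chi_j$ are $O(|\ell|^{-1})$, and $e_2\chi_j=0$. Near $o$, the function $fD\chi_j$ is $O(j^{-1})$, and its gradient and that of $\chi_j$ are $O(j^{-1}r^{-1})$. These terms are supported where $ce^{-j}\leqslant r\leqslant Ce^{-j/2}$.

With Lemma~\ref{lem:hardy}, it follows that $(\chi_j\kappa)^-\to\kappa^-$ in $H^1$ and $\cE(\chi_j\kappa)\to\cE(\kappa)$ in $L^2(a\,dm)$. Apply Proposition~\ref{prop:identity} to $\chi_j\kappa$, discard the term in $\Pi$, and use Fatou's lemma.
\end{proof}

\subsection{Tensors with fixed conformal class}

View $\overline\Omega$ as an orbifold, by reflection in the rods. Let $\mathcal H$ be the space of real parts of its holomorphic quadratic differentials. In a half-plane coordinate, these differentials are real on the boundary and have at most simple poles at the corners, so $\dim\mathcal H=n-3$. For $q\in\mathcal H$, put
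\[
J_q(\kappa):=\int_\Omega\langle\kappa|_{T\Omega},q\rangle\,dA_h.
\]
This functional is bounded on $H^1\subset L^4$, because $\rho^{-1}\in L^{4/3}(dV)$. It vanishes when $\kappa|_{T\Omega}$ is a multiple of $h$. It also vanishes when $\kappa|_{T\Omega}=\cL_Vh$ with $V$ tangent to the rods, by integration by parts.

\begin{lemma}\label{lem:fixed}
Let $\kappa\neq0$ be a smooth TT tensor. Then $\cQ(\kappa)>0$ if $\kappa$ is odd, or if $\kappa$ is even and $J_q(\kappa)=0$ for all $q\in\mathcal H$.
\end{lemma}

\begin{proof}
\emph{The odd case.} The tensor $\kappa$ is tangent to a path $h+G_{ij}(d\phi_i+t\alpha_i)(d\phi_j+t\alpha_j)$. The one-forms $\alpha_i$ on $\Omega$ are bounded, by smoothness in the local models. The scalar curvature along this path is $12-\frac{t^2}4|d\alpha|_G^2$. After cutting off, this gives $\cQ(\kappa)\geqslant\frac12\int|d\alpha|_G^2\,dV$. If $\cQ(\kappa)\leqslant0$, then $\alpha$ is exact, so $\kappa=\cL_Zg$ over $\Omega$ for a bounded vertical field $Z$. Since $\kappa$ is divergence-free and the set over $\partial\Omega$ has codimension two, $\int|\kappa|^2dV=0$.

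\emph{The even case.} By Hodge theory on the orbifold $\overline\Omega$, the trace-free part of $\kappa|_{T\Omega}$ is that of $\cL_Vh$ for a smooth reflection-invariant vector field $V$. This field is smooth in the local models. So
\[
\kappa-\cL_Vg=(2bh+\rho\xi)+(f_0-c)g,
\]
with smooth summands, $c$ constant and $\int f_0\,dV=0$. By \eqref{eq:Q},
\[
\cQ(\kappa)=\cQ(2bh+\rho\xi-cg)+3\int\bigl(|df_0|^2-4f_0^2\bigr)\,dV.
\]
Both terms are nonnegative, by Lemma~\ref{lem:positive} and the Lichnerowicz inequality.

If both vanish, then $b=c=0$, $\xi$ is parallel, and $\Hess_gf_0=-f_0g$ by Bochner's formula. The smooth tensor $\rho\xi$ is vertical and trace-free, so rotation invariance makes it vanish over the rods. As its norm is constant, $\xi=0$. Thus $\kappa$ is a Lie derivative of $g$ and is TT, so $\kappa=0$.
\end{proof}

\subsection{Tensors transverse to the conformal class}

\begin{proposition}\label{prop:key}
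Let $q\in\mathcal H$, and let $\kappa\in H^1$ be an even TT tensor such that $\cQ(\kappa,\cdot)=J_q$ on even tensors. Then $\cQ(\kappa)\leqslant0$. If $q=0$, then $\kappa=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: regularity.} We have $L\kappa=2q/\rho$, so $\kappa$ is smooth over $\Omega$. Near $\partial\Omega$, the function $\sqrt\eps/\rho=2/|d\rho|$ is at most a multiple of the inverse distance to the corners, so it lies in $L^2$. Apply the standard estimate
\[
\int\zeta^2|\nabla^2\kappa|^2\leqslant C\int\zeta^2|\nabla^*\nabla\kappa|^2+(\zeta^2+|d\zeta|^2)\bigl(|\nabla\kappa|^2+|\kappa|^2\bigr)
\]
to uniformly Lipschitz cutoffs $\zeta$ of $\sqrt\eps$. This gives $\sqrt\eps\,\nabla^2\kappa\in L^2(\Omega_0)$.

\emph{Step 2: normalization at $o$.} Consider $\kappa_0:=\kappa+cg+\cL_{V_0}g$, with $V_0$ compactly supported in $\Omega$. Since $\Hess\ell(o)$ is nondegenerate, we can choose $c$ and $V_0(o)$ so that $f=O(r^2)$ for $\kappa_0$. Then $\dot w=O(r^2)$.

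By \eqref{eq:alg} and \eqref{eq:Dw}, $|dw|$ is comparable to $|d\ell|$ near $o$, so $o$ is also a nondegenerate critical point of $w$. A choice of $\nabla V_0(o)$ therefore removes the quadratic term of $\dot w$. Thus $\kappa_0$ is admissible.

\emph{Step 3: the inequality.} By Lemma~\ref{lem:extension} and Proposition~\ref{prop:density}, there are vector fields $V_j$, compactly supported in $\Omega^*$, such that the admissible tensors $\kappa_j:=\kappa_0+\cL_{V_j}g$ satisfy $\cE(\kappa_j)\to0$ in $L^2(a\,dm)$. Write $f_j,b_j$ for the components of $\kappa_j$.

Modulo Lie derivatives, $\kappa_j^-=\kappa-(\kappa_j^+-cg)$. The horizontal part of $\kappa_j^+-cg$ is a multiple of $h$, so $\cQ(\kappa,\kappa_j^+-cg)=J_q(\kappa_j^+-cg)=0$. Hence
\[
\cQ(\kappa)=\cQ(\kappa_j^-)-\cQ(\kappa_j^+-cg).
\]
By Lemmas~\ref{lem:extension} and~\ref{lem:positive},
\begin{equation}\label{eq:main}
\cQ(\kappa)+\int Uf_j^2\,dm+12\int\bigl(b_j^2+(b_j-c)^2\bigr)\,dV\leqslant\int a|\cE(\kappa_j)|^2\,dm\longrightarrow0.
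\end{equation}
In particular $\cQ(\kappa)\leqslant0$.

\emph{Step 4: the case $q=0$.} Now $\kappa$ is smooth and $\cQ(\kappa)=0$. By \eqref{eq:main}, $c=0$, and $f_j$, $b_j$ and $\cE(\kappa_j)$ tend to zero in $L^2_{\rm loc}(\Omega^*)$. By \eqref{eq:split} and \eqref{eq:E}, the horizontal part of $\kappa_j$ tends to zero in $H^{-1}_{\rm loc}$. So $\cL_{V_j}h\to-\kappa_0|_{T\Omega}$ in $H^{-1}_{\rm loc}$, while $V_j\rho$ and $V_jw$ converge in $L^2_{\rm loc}$.

Since $\rho w$ is not constant along a rod, $d\rho\wedge dw\neq0$ on some ball $B_1\subset\Omega^*$, and $V_j$ converges in $L^2(B_1)$. Korn's inequality in its $H^{-1}$ form \cite{Cia10} gives
\[
\|V\|_{L^2(\Omega')}\leqslant C\bigl(\|\cL_Vh\|_{H^{-1}(\Omega')}+\|V\|_{L^2(B_1)}\bigr)
\]
on every connected smooth domain $\Omega'\Subset\Omega^*$ containing $B_1$. Hence $V_j\to V$ in $L^2_{\rm loc}(\Omega^*)$, where
\[
\cL_Vh=-\kappa_0|_{T\Omega}\qquad\text{and}\qquad V\ell\text{ is bounded}.
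\]
The first equation makes $V$ smooth on $\Omega^*$. Along any curve, it gives a linear ordinary differential equation for $(V,\nabla V)$, with coefficients smooth on $\overline\Omega$. So $V$ extends smoothly to $\overline\Omega$. The second condition then makes $V$ tangent to the rods. Thus $J_{q'}(\kappa)=J_{q'}(\kappa_0)=0$ for all $q'\in\mathcal H$, and Lemma~\ref{lem:fixed} gives $\kappa=0$.
\end{proof}

\section{Proof of the main theorems and first consequences}

\subsection{Nondegeneracy and the index}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The operator $L$ preserves parity. It is positive on odd TT tensors by Lemma~\ref{lem:fixed}. It has no kernel on even ones, by Proposition~\ref{prop:key} with $q=0$. This proves nondegeneracy.

By Lemma~\ref{lem:fixed}, the map $\kappa\mapsto(q\mapsto J_q(\kappa))$ embeds the negative space of $L$ in $\mathcal H^*$. So the index is at most $n-3$.

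Since $L$ is invertible, each $q\in\mathcal H$ determines an even TT tensor $\kappa_q\in H^1$ with $\cQ(\kappa_q,\cdot)=J_q$ on even TT tensors. Both sides vanish on Lie derivatives and on multiples of $g$, so this holds on all even tensors. The linear map $q\mapsto\kappa_q$ is therefore injective, and $\cQ\leqslant0$ on its image by Proposition~\ref{prop:key}. As $L$ has no kernel, the index is at least $n-3=b_2-1$.
\end{proof}

\begin{remark}
The proof identifies the negative space with $\mathcal H^*$, equivariantly for isometries normalizing the torus. The deck group of the quotient $Z^{(k)}$ of \cite[Section~6.3]{Ozu26} rotates the polygon, and the quotient polygon has two or three corners and one cone point. The invariant part of $\mathcal H$ therefore has dimension one or two. So these quotients are unstable too.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
If $b_2\leqslant1$, the only toric Einstein metrics are the round and Fubini-Study metrics \cite[Theorem~1.4]{LS26}, which are known to be stable. If $b_2\geqslant2$, the index is positive.

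Toric solutions of \eqref{eq:einstein} with bounded Euler characteristic are compact in the smooth topology, modulo diffeomorphisms \cite[Appendix~C]{LS26}. Suppose that infinitely many pairwise nonisometric ones converge to $g$. By Ebin's theorem \cite{Ebi70}, we may place them in a slice at $g$, and their isometry groups are then subgroups of that of $g$. Since $\chi(M)>0$, the maximal tori of this group have dimension two. After conjugating, all the metrics are invariant under one of them. Their normalized differences with $g$ then subconverge to a nonzero invariant infinitesimal Einstein deformation. This contradicts Theorem~\ref{thm:main}.
\end{proof}

\subsection{Uniqueness}

For a cyclic list $\mathfrak R$ of rod vectors, let $N(\mathfrak R)$ be the number of smooth invariant solutions of \eqref{eq:einstein}, modulo equivariant diffeomorphisms preserving each rod. The following statement is the input from \cite{LS26}. Part (i) is the implicit function theorem in the deformation theory of its Section~4. Part (ii) combines the compactness theorem, the gluing theorem and its converse from its Section~5 with the angle bound of its Section~6. Part (iii) is the existence theorem of its Section~9.

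\begin{proposition}[Li-Sun]\label{prop:LS}
Let $\mathfrak R$ and $\mathfrak R'$ have rod vectors in $\{\pm A,\pm B,\pm C\}$. Suppose that, in a suitable lattice basis, $\mathfrak R'$ is obtained from $\mathfrak R$ by one of the replacements
\[
B,A\longmapsto B,C,A\qquad\text{or}\qquad B,A\longmapsto B,A,B,A
\]
at a corner. Let $\mathcal M$ be the moduli space of solutions of \eqref{eq:einstein} for $\mathfrak R'$ with cone angle $2\pi$ along the old rods and a common cone angle $2\pi\beta$, $\beta\geqslant1$, along the new ones.
\begin{enumerate}
\item[(i)] Near a nondegenerate metric, $\beta:\mathcal M\to[1,\infty)$ is a local homeomorphism.
\item[(ii)] If all smooth solutions for $\mathfrak R$ are nondegenerate, then $\mathcal M$ is the union of a compact set and at most $N(\mathfrak R)$ half-open arcs. These are obtained by gluing a Ricci-flat metric at the chosen corner.
\item[(iii)] $N(\mathfrak R')\geqslant1$.
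\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
\emph{A fixed action.} We show by induction on the number $n$ of rods that $N=1$. For $n\leqslant3$, the manifold is $\mathbb S^4$ or $\mathbb{CP}^2$, and the solution is unique and nondegenerate \cite[Theorems~1.4 and~7.4]{LS26}.

Let $\mathfrak R'$ have $n\geqslant4$ rods. If three consecutive rod directions are distinct, delete the middle one. Otherwise two directions alternate, and we delete two consecutive rods. In both cases we obtain a shorter list $\mathfrak R$ as in Proposition~\ref{prop:LS}. By induction $N(\mathfrak R)=1$, and the solution is nondegenerate.

By Theorem~\ref{thm:main}, every metric in $\mathcal M$ is nondegenerate. So $\mathcal M$ is a one-dimensional manifold with boundary $\{\beta=1\}$, and $\beta$ is strictly monotone on each component. The component of a smooth solution therefore contains no other smooth solution. It is not compact either, since $\beta$ has no maximum on it. Being closed in $\mathcal M$, it must contain the arc given by (ii). Hence $N(\mathfrak R')\leqslant1$, and (iii) gives equality.

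\emph{The manifolds $M_k$ and $N_k$.} It remains to see that each has only one action preserving an Einstein metric. Let $s_i$ be the self-intersection number of the $i$-th invariant sphere. Integrating Lemma~\ref{lem:weyl}(c) over this sphere gives $2-|s_i|>0$, so $|s_i|\leqslant1$. This is the mechanism behind the inequality $\chi\geqslant3|\tau|$ of \cite{BL26,LS26}.

With signs chosen so that $\det(v_i,v_{i+1})=1$, we have $v_{i-1}+v_{i+1}=-s_iv_i$ and $\sum s_i=3\tau$. On the spin manifold $M_k$, all the $s_i$ are even, hence zero, and two rod directions alternate. On $N_k$, we have $3\tau=-3(k+1)=-n$, so all the $s_i$ equal $-1$, and the directions repeat the cycle $A,C,B$. In both cases the action is determined up to equivalence \cite{OR70}, and the first part applies.
\end{proof}

\section{Further questions}

Theorem~\ref{thm:main} holds for every torus action, but we do not prove uniqueness for actions with four or more rod directions. For these, Corollary~\ref{cor:finite} gives only finiteness. We expect that every action preserves at most one Einstein metric. It also remains to decide which of these actions preserve one at all.

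A nonlinear version of Proposition~\ref{prop:identity} would compare two solutions directly, and would remove the use of Proposition~\ref{prop:LS}. We have not found one. Finally, our argument says nothing about deformations which break the torus symmetry, so $b_2-1$ is only a lower bound for the total number of unstable directions.

\end{document}
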